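\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sF}{\mathsf F}
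\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}

\title{The Kazhdan--Lusztig correspondence and rigid modules for the triplet $W$-algebra $\W_{p_+,p_-}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the category of $\W_{p_+,p_-}$-modules, taken modulo the Virasoro minimal simple modules, is a modular tensor category. It is braided equivalent to the module category of a quasi-Hopf form of the quantum group $\g_{p_+,p_-}$. We then recover the whole abelian category of $\W_{p_+,p_-}$-modules from the quantum group, compute the fusion rules of the projective covers of the minimal simple modules, and classify all rigid modules.
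\end{abstract}

\section{Introduction}

Fix coprime integers $p_->p_+\geq 2$. The triplet $W$-algebra $\W_{p_+,p_-}$ of Feigin, Gainutdinov, Semikhatov and Tipunin \cite{FGST1} is a vertex operator algebra of central charge
\[
c_{p_+,p_-}=1-6\frac{(p_+-p_-)^2}{p_+p_-}
\]
whose simple quotient is the Virasoro minimal model. In \cite{FGST2} these authors study a finite-dimensional quantum group $\g_{p_+,p_-}$ and propose it as the Kazhdan--Lusztig dual of $\W_{p_+,p_-}$. The two module categories cannot be equivalent. The quantum group has $2p_+p_-$ simple modules, and $\W_{p_+,p_-}$ has the simple modules of the minimal model in addition. McRae and Sopin \cite{MS2} list the proof of a precise form of the correspondence among the main open problems on $\W_{p_+,p_-}$.

Adamovi\'c--Milas \cite{AM} and Tsuchiya--Wood \cite{TW} proved $C_2$-cofiniteness and classified the simple modules, and Nakano \cite{Na1} determined their projective covers. The module category $\cC$ is braided monoidal by \cite{H,HLZ}. For the algebras with $p_+=1$ the correspondence is a theorem \cite{GN,CLR}. McRae \cite{Mc} has recently proved rigidity and modularity for all simple, self-contragredient, $\Z_{\geq0}$-graded $C_2$-cofinite algebras. The algebra $\W_{p_+,p_-}$ is neither simple nor self-contragredient, and $\cC$ is not rigid \cite{GRW0}.

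Fusion rules for $\cC$ were predicted in \cite{GRW0,R,W}. The work closest to ours is Nakano's paper \cite{Na2}, on which we build. It proves that a finite list of indecomposable modules are rigid, and it computes a fusion ring containing them. It conjectures that the Serre quotient $\cC/\cS$ by the minimal simple modules is a braided tensor category, and it notes the resemblance of this quotient to $\g_{p_+,p_-}$-modules. It leaves aside the projective covers $\Pi_h$ of the minimal simple modules. For $(p_+,p_-)=(2,3)$, Gaberdiel, Runkel and Wood \cite{GRW} proposed the structure of $\Pi_0$ and deduced its products with most of the previously known modules.

We prove the following for all $(p_+,p_-)$.
\begin{enumerate}
\item The quotient $\cC/\cS$ is a modular tensor category. It is braided equivalent to the category of modules over $\g_{p_+,p_-}$, equipped with a quasi-Hopf structure (Theorem \ref{KL}).
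\item The abelian category $\cC$ is obtained from the quantum group by an explicit gluing (Theorem \ref{abelian}).
\item The missing fusion rules, including $\Pi_h\boxtimes\Pi_{h'}$, are given by Proposition \ref{KPi} and Theorem \ref{PiPi}.
\item The rigid objects of $\cC$ are classified by a condition on quantum group modules (Theorem \ref{rigid}). They include continuous families of indecomposable modules.
\end{enumerate}
We do not give a quantum group model for the associativity and braiding isomorphisms of $\cC$ itself on products of the $\Pi_h$. We determine those products as modules, and we determine the constraints after passing to $\cC/\cS$.

In Section \ref{secW} we state the results on $\cC$ that we use.

In Section \ref{secQ} we construct the braided category of $\g_{p_+,p_-}$-modules and characterize it. The construction adapts those of \cite{AG,CGR,Ne}.

In Section \ref{secKL} we prove the correspondence. The route through tilting modules and de-equivariantization is that of Gannon and Negron \cite{GN}; see also \cite{MY}. The extension from tilting modules to all modules follows \cite{BEO}.

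In Section \ref{secT} we locate the $\Pi_h$ on the quantum group side and describe the thick blocks, by a gluing of the kind introduced in \cite{MV}.

In Section \ref{secF} we prove an exactness property of $\boxtimes$, using a variant of the logarithmic deformation of \cite{FFHST}. We deduce the fusion rules and the classification of rigid modules.

\section{The triplet $W$-algebra $\W_{p_+,p_-}$ and the category $\cC$}\label{secW}

From now on $p=p_+$, $q=p_-$, $\W=\W_{p,q}$, $r^\vee=p-r$ and $s^\vee=q-s$. Pairs $(r,s)$ satisfy $1\leq r\leq p$ and $1\leq s\leq q$. Such a pair is \emph{interior} if $r<p$ and $s<q$. We put $h_{r,s}=\bigl((rq-sp)^2-(p-q)^2\bigr)/4pq$. The symbol $[M:Y]$ denotes a composition multiplicity, and $nM$ denotes $M^{\oplus n}$.

\subsection{Simple and logarithmic modules}

Let $\cC$ be the category of grading-restricted generalized $\W$-modules. It is a finite abelian category. It is braided monoidal, with unit $\W$, right exact product $\boxtimes$ and twist $\theta=e^{2\pi iL_0}$ \cite{H,HLZ}. Let $M^*$ denote the contragredient. By \cite{ALSW} there are natural isomorphisms
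\begin{equation}\label{GV}
\Hom(M\boxtimes N,Y)\simeq\Hom(M,[N,Y]),\qquad [N,Y]:=(N\boxtimes Y^*)^*.
\end{equation}
The simple modules are the $2pq$ modules $\X^\pm_{r,s}$ and the \emph{minimal} modules $L(h_{r,s})=L(h_{r^\vee,s^\vee})$, with $(r,s)$ interior \cite{AM,TW}. Their projective covers are denoted by $\PP^\pm_{r,s}$ and $\Pi_h$. We abbreviate
\[
Z=\X^-_{1,1},\qquad L=L(h_{1,1}),\qquad \Pi=\Pi_{h_{1,1}}.
\]

\begin{prop}[\cite{Na1}, see also {\cite[Sections 3, 4]{Na2}}]\label{known1}
Let $(r,s)$ be interior and $h=h_{r,s}$.
\begin{enumerate}
\item The block $\cC_h$ containing $L(h)$, called a thick block, has four further simple objects: $\X^+_{r,s}$, $\X^-_{r^\vee,s}$, $\X^-_{r,s^\vee}$ and $\X^+_{r^\vee,s^\vee}$.
\item For simple $Y$, the spaces $\Ext^1(L(h),Y)$ and $\Ext^1(Y,L(h))$ are one-dimensional if $Y=\X^+_{r,s}$ or $\X^+_{r^\vee,s^\vee}$. They vanish otherwise.
\item The non-split extension $0\to\X^+_{r,s}\to\K_{r,s}\to L(h)\to0$ satisfies $\Ext^1(\K_{r,s},L(h))=0$. Moreover $\K_{1,1}=\W$.
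\item There are modules $\Q^{\pm,1}_{r,s}$ and $\Q^{\pm,2}_{r,s}$ with three socle layers, with top and socle $\X^\pm_{r,s}$. The middle layer is $2\X^\mp_{r^\vee,s}$, respectively $2\X^\mp_{r,s^\vee}$, together with one copy of $L(h)$ when the sign is $+$.
\item The projective cover of each non-minimal simple object of $\cC_h$ contains $L(h)$ twice, and $[\Pi_h:L(h)]=3$.
\end{enumerate}
\end{prop}

In \cite{Na2} the modules in (4) are written $\Q(\X^\pm_{r,s})_{r^\vee,s}$ and $\Q(\X^\pm_{r,s})_{r,s^\vee}$. For non-interior $(r,s)$ we put $\K_{r,s}=\X^+_{r,s}$.

\subsection{Known fusion rules}

Define polynomials by $U_0=1$, $U_1(y)=y$ and $U_{n+1}=yU_n-U_{n-1}$. Put $\pi^+_r=U_{2p-r-1}+U_{r-1}$ for $r<p$, and $\pi^+_p=U_{p-1}$. Define $\pi^-_s$ in the same way with $q$ in place of $p$.

\begin{prop}[{\cite[Sections 4, 5]{Na2}}]\label{known2}
\mbox{}
\begin{enumerate}
\item $\X^\pm_{r,s}\boxtimes L(h)=0$, and the $L(h)$ multiply by the fusion rules of the minimal model.
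\item The modules $\K_{r,s}$, $\Q^{\pm,i}_{r,s}$ and $\PP^\pm_{r,s}$ are rigid and self-dual.
\item In the split Grothendieck ring of $\cC$, put $y=[\K_{2,1}]$ and $x=[\K_{1,2}]$. Then
\begin{align*}
[\K_{r,s}]&=U_{r-1}(y)U_{s-1}(x),&[\Q^{+,1}_{r,s}]&=\pi^+_r(y)U_{s-1}(x),\\
[\PP^+_{r,s}]&=\pi^+_r(y)\pi^-_s(x),&[\Q^{+,2}_{r,s}]&=U_{r-1}(y)\pi^-_s(x).
\end{align*}
\item $\X^\pm_{1,1}\boxtimes\K_{r,s}=\X^\pm_{r,s}$ and $Z\boxtimes Z=\W^*$. On the modules $\Q^{\pm,i}_{r,s}$ and $\PP^\pm_{r,s}$, the functor $\X^+_{1,1}\boxtimes-$ preserves the isomorphism class and $Z\boxtimes-$ reverses the sign.
\end{enumerate}
\end{prop}

Let $\cS$ be the category of direct sums of minimal simple modules. By Propositions \ref{known1}(2) and \ref{known2}(1), it is a Serre subcategory and a tensor ideal. For any $M$, the module $L\boxtimes M$ is the largest quotient of $M$ in $\cS$.

We also use the following standard fact.
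\begin{itemize}
\item[(R)] In an abelian monoidal category with biexact product, the cokernel of a morphism between rigid objects is rigid. Its dual is the kernel of the dual morphism.
\end{itemize}

\section{The quantum group $\g_{p_+,p_-}$}\label{secQ}

\subsection{Tilting modules}

Put $a_+=e^{\pi iq/2p}$, $a_-=e^{\pi ip/2q}$ and $\zeta_\pm=a_\pm^2$. Let $U_\pm$ be Lusztig's quantum group of $\mathfrak{sl}_2$ at $\zeta_\pm$. We use the coproduct
\[
\Delta E=1\otimes E+E\otimes K,\qquad \Delta F=K^{-1}\otimes F+F\otimes1,
\]
and the $R$-matrix whose Cartan factor on weights $m,m'$ is $a_\pm^{mm'}$.

We recall standard facts on finite-dimensional weight modules of $U_+$ \cite{An,APW}. The same facts hold for $U_-$, with $q$ in place of $p$. For $1\leq r\leq p$, let $\sL_r$ be the simple module of highest weight $r-1$. Let $\sP_r$ be the indecomposable tilting module of highest weight $2p-r-1$. Both are tilting, and their classes are $U_{r-1}$ and $\pi^+_r$ evaluated at $[\sL_2]$.

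Let $\sF_i$ be the simple module of highest weight $ip$. Its weights are $ip,(i-2)p,\dots,-ip$, each of multiplicity one, and $E,F$ act on it by zero. The $\sF_i$ multiply by the classical Clebsch--Gordan rule. The simple modules are the $\sL_r\otimes\sF_i$, and their projective covers are the tilting modules $\sP_r\otimes\sF_i$.

The category of tilting modules is the additive Karoubi envelope of the Temperley--Lieb category \cite{O}. Thus a self-dual object, with evaluation $e$ and coevaluation $\iota$ satisfying $e\iota=-\zeta_+-\zeta_+^{-1}$, defines a monoidal functor from tilting modules. This functor is braided if the self-braiding of the object is $a_+\id+a_+^{-1}\iota e$.

\begin{dfn}
Let $\cE$ be the category of finite-dimensional weight modules of $U_+\otimes U_-$. Its braiding is the product of the two braidings, multiplied by $(-1)^{mn'}$ on vectors of weights $(m,n)$ and $(m',n')$.
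\end{dfn}

The Cartan factor of this braiding is
\[
\beta\bigl((m,n),(m',n')\bigr)=a_+^{mm'}a_-^{nn'}(-1)^{mn'}.
\]
We write $\sL_{r,s}$, $\sP_{r,s}$ and $\sF_{i,j}$ for outer tensor products. Let $\cT\subset\cE$ consist of the direct sums of outer products of tilting modules. Let $\cZ\subset\cE$ consist of the direct sums of the $\sF_{i,j}$ with $i+j$ even. The weights of objects of $\cZ$ lie in the lattice
\[
\Xi=\{(ip,jq)\mid i+j\text{ even}\}.
\]
For $\lambda=(ip,jq)\in\Xi$ and $\mu=(m,n)$ we have
\begin{equation}\label{transp}
\beta(\lambda,\mu)\beta(\mu,\lambda)=(-1)^{(i+j)(qm+pn)}=1,\qquad
\beta(\lambda,\lambda)=e^{\pi \sqrt{-1}\,pq(i+j)^2/2}=1.
\end{equation}
In particular the objects of $\cZ$ are \emph{transparent}: their double braiding with every object is trivial.

\subsection{The braided category $\cG$}

Following \cite{FGST2}, let $\g=\g_{p,q}$ be the algebra generated by $K,e_\pm,f_\pm$ with the relations
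\begin{gather*}
K^{2pq}=1,\qquad e_\pm^{p_\pm}=f_\pm^{p_\pm}=0,\qquad
[e_\pm,f_\pm]=\frac{K^{p_\mp}-K^{-p_\mp}}{\zeta_\pm-\zeta_\pm^{-1}},\\
Ke_\pm K^{-1}=e^{2\pi i/p_\pm}e_\pm,\qquad Kf_\pm K^{-1}=e^{-2\pi i/p_\pm}f_\pm,
\end{gather*}
and with $e_+,f_+$ commuting with $e_-,f_-$.

Let $\widehat\cE$ be the category of finite-dimensional weight modules over the product of the two small unrolled quantum groups (cf.\ \cite{CGP}). An object is a $\Z^2$-graded space with operators $E_\pm,F_\pm$ that satisfy the relations of $U_+\otimes U_-$ and $E_\pm^{p_\pm}=F_\pm^{p_\pm}=0$. It is rigid and braided by the same formulas as $\cE$.

For $\nu\in p\Z\times q\Z$, let $\C_\nu\in\widehat\cE$ be the one-dimensional module of weight $\nu$. The simple objects of $\widehat\cE$ are the $\C_\nu\otimes\sL_{r,s}$, and their projective covers are the $\C_\nu\otimes\sP_{r,s}$.

Let $\A=\bigoplus_{\lambda\in\Xi}\C_\lambda$ be the algebra generated by invertible elements $t_1,t_2$ of weights $(2p,0)$ and $(p,q)$, with $t_1t_2=(-1)^{pq}t_2t_1$. We have $\beta((2p,0),(p,q))=(-1)^{pq}$. So by \eqref{transp}, $\A$ is a commutative transparent algebra in $\Ind\widehat\cE$.

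\begin{dfn}
Let $\cG$ be the braided monoidal category of finitely generated $\A$-modules in $\Ind\widehat\cE$, with product $\otimes_\A$. Let $\Psi=\A\otimes-:\cE\to\cG$.
\end{dfn}

\begin{prop}\label{G}
The category $\cG$ is a finite braided tensor category, and its transparent objects are the multiples of the unit. It is equivalent to $\g$-mod as an abelian category. Its tensor product comes from a quasi-Hopf structure on the algebra $\g$.
\end{prop}

\begin{proof}
Every object is free over $\A$ as a graded space, so $\otimes_\A$ is exact. Every object is the cokernel of a morphism between objects $\A\otimes X$ with $X\in\widehat\cE$. Hence $\cG$ is rigid by (R).

Let $N\in\cG$. The operator $t_1$ on $N$ commutes with $E_\pm$ and $F_\pm$. The operator $t_2$ commutes with $E_\pm$, and $F_\pm t_2=(-1)^{p_\mp}t_2F_\pm$. On vectors of weight $(m,n)$ put
\begin{gather*}
t_2'=t_2\,(\sqrt{-1})^{qm},\qquad K=e^{\pi i(m/p+n/q)},\\
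e_+=(-1)^nE_+,\qquad f_+=F_+,\qquad e_-=E_-,\qquad f_-=(-1)^mF_-.
\end{gather*}
Then $t_1$ and $t_2'$ commute with each other and with $K,e_\pm,f_\pm$. The latter operators satisfy the relations of $\g$, because $K^q=(-1)^n\zeta_+^m$ and $K^p=(-1)^m\zeta_-^n$. The eigenvalue of $K$ identifies $\Z^2/\Xi$ with the group of $2pq$-th roots of unity. Therefore $N\mapsto N/(t_1-1,t_2'-1)N$ is an equivalence $\cG\simeq\g$-mod.

The dimension of this quotient is the rank of $N$ over $\A$, which is multiplicative. So the forgetful functor is a quasi-fiber functor, and reconstruction gives the quasi-Hopf structure \cite[Section 6.1]{EGNO}.

Finally let $N$ be transparent. Let $v$ be the lowest weight vector of $\sL_{2,1}$, and let $u\in N$ be a weight vector of weight $\mu$. The double braiding of $u\otimes v$ has component $\beta(\mu,(-1,0))\beta((-1,0),\mu)\,u\otimes v=K^{-q}u\otimes v$ in $N\otimes v$. Hence $K^q=1$ on $N$. Likewise $K^p=1$, so $K=1$. This forces $e_\pm=f_\pm=0$.
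\end{proof}

\subsection{A characterization of $\cG$}

\begin{lem}\label{unique}
Let $\cD$ be a finite braided tensor category, and let $\Phi:\cE\to\cD$ be an exact braided monoidal functor. Let $Z\in\cD$ satisfy $Z\otimes Z\simeq\one$. Assume the following.
\begin{itemize}
\item[(a)] $\Phi(\sF_{i,j})\simeq(i+1)(j+1)Z^{\otimes(i+j)}$.
\item[(b)] The objects $Z^{\otimes\epsilon}\otimes\Phi(\sL_{r,s})$, for $\epsilon=0,1$, are the simple objects of $\cD$, each occurring once. Their projective covers are the $Z^{\otimes\epsilon}\otimes\Phi(\sP_{r,s})$.
\end{itemize}
Then there is a braided monoidal equivalence $\cD\simeq\cG$ that carries $\Phi$ to $\Psi$.
\end{lem}

\begin{proof}
By the description of $\widehat\cE$, the pair $(\cG,\Psi)$ satisfies (a) and (b) with $Z=\A\otimes\C_{(p,0)}$. So it suffices to describe $(\cD,\Phi)$ in terms of $\cE$ alone.

Let $\Phi^R:\Ind\cD\to\Ind\cE$ be the right adjoint of $\Phi$. By (a) and (b), $\Phi$ preserves projectives, and every indecomposable projective of $\cD$ is a summand of the image of a projective. Hence $\Phi^R$ is exact and faithful, and it preserves direct sums. The object $O=\Phi^R(\one)$ is a commutative algebra, and $\Phi^R\Phi\simeq O\otimes-$ because $\cE$ is rigid. By the Barr--Beck theorem, $\Ind\cD$ is the category of $O$-modules, with $\Phi$ corresponding to $O\otimes-$.

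By (a), $\Phi$ restricts to a braided functor $\omega$ from $\cZ$ to the multiples of $\one$, that is, to vector spaces. Thus $\omega$ is a fiber functor on the symmetric category $\cZ$. The largest subobject of $O$ in $\Ind\cZ$ is the algebra $O_\omega=\omega^R(\C)$. It contains $\sF_{i,j}$ with multiplicity $(i+1)(j+1)$ for $i+j$ even. On the other hand,
\[
[O:\sL_{r,s}\otimes\sF_{i,j}]=\dim\Hom\bigl(\Phi(\sP_{r,s}\otimes\sF_{i,j}),\one\bigr).
\]
By (a) and (b), this equals $(i+1)(j+1)$ if $r=s=1$ and $i+j$ is even, and it vanishes otherwise. Hence $O=O_\omega$.

The category $\cZ$ is generated by $\sF_{1,1}$, so any two of its fiber functors over $\C$ are isomorphic \cite[Theorem 3.2]{DM}. Therefore the algebra $O$ does not depend on $(\cD,\Phi)$. It is transparent, so $O$-modules form a braided category. The equivalence $N\mapsto\Phi(N)\otimes_{\Phi(O)}\one$ onto $\Ind\cD$ is braided monoidal, and $\cD$ corresponds to the modules of finite length.
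\end{proof}

\section{The Serre quotient $\cC/\cS$}\label{secKL}

Let $j^*:\cC\to\cD:=\cC/\cS$ be the quotient functor. Since $\cC$ is finite, $j^*$ has a left adjoint $j_!$ and a right adjoint $j_*$, both fully faithful. Let $\cI$ be the category of direct sums of the $\PP^\pm_{r,s}$. The functor $j^*$ identifies $\cI$ with the projective objects of $\cD$.

The image of $j_!$ consists of the cokernels of morphisms in $\cI$. Equivalently, it consists of the $M$ with $\Hom(M,\cS)=\Ext^1(M,\cS)=0$. The image of $j_*$ is given by $\Hom(\cS,M)=\Ext^1(\cS,M)=0$. We keep the names $\X^\pm_{r,s}$, $Z$ and $\PP^\pm_{r,s}$ for the images of these modules in $\cD$.

\subsection{The tensor structure of $\cD$}

\begin{lem}\label{ideal}
We have $P\boxtimes M\in\cI$ for all $P\in\cI$ and $M\in\cC$. Moreover $M\in\cS$ if and only if $P\boxtimes M=0$ for all $P\in\cI$.
\end{lem}

\begin{proof}
The module $[M,L(h)]$ lies in $\cS$. So by \eqref{GV}, $P\boxtimes M$ has no minimal quotient. In particular $P\boxtimes\cS=0$.

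The functor $P\boxtimes-$ is exact because $P$ is rigid. Hence $P\boxtimes\X^+_{r,s}\simeq P\boxtimes\K_{r,s}$, and $P\boxtimes\X^-_{r,s}\simeq(P\boxtimes Z)\boxtimes\K_{r,s}$. Both are projective, since $\K_{r,s}$ is rigid. By induction on length, $P\boxtimes M$ is projective, so it lies in $\cI$.

If $M\notin\cS$, then $\Hom(P\boxtimes M,\W^*)=\Hom(P,M^*)$ is non-zero for some $P\in\cI$.
\end{proof}

\begin{prop}\label{quot}
The category $\cD$ is a finite ribbon tensor category, and $j^*$ is a braided monoidal functor. Moreover:
\begin{enumerate}
\item $j_*\one=\W$, $j_!\one=\W^*$ and $j_!N\boxtimes M\simeq j_!(N\otimes j^*M)$;
\item the dual of $j^*M$ is $j^*(M^*)$;
\item every rigid $R\in\cC$ satisfies $R\simeq j_*j^*R$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{ideal}, a complex $\xi$ in $\cC$ becomes exact in $\cD$ if and only if $P\boxtimes\xi$ is exact for all $P\in\cI$. In particular, the morphisms inverted by $j^*$ are stable under $-\boxtimes M$. So the braided monoidal structure and the twist descend to $\cD$.

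If $\xi$ is a short exact sequence in $\cC$, then $P\boxtimes\xi$ consists of projectives and splits. Hence $P\boxtimes\xi\boxtimes M$ is exact, and the product of $\cD$ is biexact. The projectives of $\cD$ are rigid, so $\cD$ is rigid by (R). Its unit $\X^+_{1,1}$ is simple.

Proposition \ref{known1}(2) and the non-split sequence for $\W=\K_{1,1}$ give $\Hom(\cS,\W)=\Ext^1(\cS,\W)=0$. Thus $\W=j_*\one$, and dually $\W^*=j_!\one$. The image of $j_!$ is a tensor ideal, by Lemma \ref{ideal} and right exactness. This proves (1).

By (1) and \eqref{GV},
\[
\Hom_\cD(N\otimes j^*M,\one)=\Hom(j_!N\boxtimes M,\W^*)=\Hom_\cD(N,j^*(M^*)),
\]
naturally in $N$ and $M$. This proves (2). Since $\theta_{M^*}=(\theta_M)^*$, it also shows that the twist is a ribbon structure.

For rigid $R$ we have $\Hom(M,R)=\Hom(M\boxtimes R^\vee,j_*\one)=\Hom_\cD(j^*M,j^*R)$. This proves (3).
\end{proof}

\subsection{The Kazhdan--Lusztig correspondence}

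The first half of the next lemma has a Virasoro counterpart in \cite{MS1}.

\begin{lem}\label{tilt}
There is a braided monoidal functor $\Phi_0:\cT\to\cC$ with
\begin{align*}
\Phi_0(\sL_{r,s})&=\K_{r,s},&\Phi_0(\sP_r\otimes\sL_s)&=\Q^{+,1}_{r,s},\\
\Phi_0(\sP_{r,s})&=\PP^+_{r,s},&\Phi_0(\sL_r\otimes\sP_s)&=\Q^{+,2}_{r,s},
\end{align*}
where $(r,s)$ is interior in the formulas on the right.
\end{lem}

\begin{proof}
Let $\K$ be $\K_{2,1}$ or $\K_{1,2}$, with evaluation $e$, coevaluation $\iota$ and $d=e\iota$. By Proposition \ref{known2}, $\K\boxtimes\K$ is $\W\oplus\K_{3,1}$, $\W\oplus\K_{1,3}$ or, when $p=2$, $\Q^{+,1}_{1,1}$. In each case $\End(\K\boxtimes\K)$ has dimension at most two. The morphism $\iota e$ is non-zero by rigidity. It is not a multiple of the identity, since $\K\boxtimes\K$ is not a summand of $\W$. So the self-braiding has the form $c=a\,\id+b\,\iota e$.

Expanding the identity $(1\boxtimes e)(c\boxtimes1)(1\boxtimes c)=e\boxtimes1$ gives
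\[
(a^2+abd+b^2)\,1\boxtimes e+ab\,e\boxtimes1=e\boxtimes1.
\]
The morphisms $1\boxtimes e$ and $e\boxtimes 1$ correspond by duality to $\iota e$ and $\id$, so they are independent. Hence $b=a^{-1}$ and $d=-a^2-a^{-2}$.

To find $a$ we use the free field realization \cite[Sections 3.2, 4.3]{Na2}. The module $\K$ is generated by a vector $|\alpha\rangle$ of a lattice module, where $\alpha^2=q/2p$ for $\K_{2,1}$ and $\alpha^2=p/2q$ for $\K_{1,2}$. The lattice intertwining operator satisfies
\[
\Y(|\alpha\rangle,z)|\alpha\rangle=z^{\alpha^2}\bigl(|2\alpha\rangle+O(z)\bigr).
\]
It induces a morphism $f$ from $\K\boxtimes\K$ to the lattice module containing $|2\alpha\rangle$. In the notation of \cite{Na2}, this is $\mathcal V^+_{3,1}$, $\mathcal V^+_{1,3}$ or, when $p=2$, $\mathcal V^-_{1,1}$. None of these has the top $L$ of $\W$ as a composition factor. So $f\iota=0$ and $fc=af$. The morphism $fc$ corresponds to the intertwining operator $u\otimes v\mapsto e^{zL_{-1}}\Y(v,e^{\pi i}z)u$. Comparing leading terms gives $a=e^{\pi i\alpha^2}$, which is $a_+$ for $\K_{2,1}$ and $a_-$ for $\K_{1,2}$.

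We obtain braided functors $\Phi_\pm$ from the tilting modules of $U_\pm$ to $\cC$. The double braiding on $\K_{2,1}\boxtimes\K_{1,2}=\K_{2,2}$ is the scalar
\[
e^{2\pi i(h_{2,2}-h_{2,1}-h_{1,2})}=-1.
\]
Put $\Phi_0(X\otimes Y)=\Phi_+X\boxtimes\Phi_-Y$, with tensor structure given by the braiding of the two middle factors. For $X\otimes Y$ and $X'\otimes Y'$, the braiding of $\cC$ then differs from the product braiding by the double braiding of $\Phi_+X$ with $\Phi_-Y'$. This is the sign $(-1)^{mn'}$ in the definition of $\cE$. So $\Phi_0$ is braided. The stated values follow from Proposition \ref{known2}(3) and the Krull--Schmidt theorem.
\end{proof}

\begin{thm}\label{KL}
There is a braided monoidal equivalence $\cC/\cS\simeq\cG$ that sends $\K_{r,s}$ to $\Psi(\sL_{r,s})$ and $\PP^+_{r,s}$ to $\Psi(\sP_{r,s})$. Consequently $\cC/\cS$, with the twist $e^{2\pi iL_0}$, is a non-semisimple modular tensor category. It is the module category of a factorizable ribbon quasi-Hopf algebra whose underlying algebra is $\g_{p_+,p_-}$.
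\end{thm}

\begin{proof}
All projectives of $\cE$ lie in $\cT$. For $X\in\cE$ with a projective presentation $P_1\to P_0\to X\to0$, let $\Phi(X)$ be the cokernel of $j^*\Phi_0(P_1)\to j^*\Phi_0(P_0)$. This defines a right exact functor $\Phi:\cE\to\cD$. The tensor product of two presentations gives a presentation of the tensor product. We therefore get natural isomorphisms $\Phi(X)\otimes\Phi(Y)\simeq\Phi(X\otimes Y)$ that are compatible with associativity and braiding.

Tensoring with the projective object $\sP_{p,q}$ splits every exact sequence of $\cE$. Tensoring with its non-zero image is exact and faithful on $\cD$. Applied to the presentations of objects of $\cT$, these two facts show that $\Phi$ extends $j^*\Phi_0$. In particular $\Phi$ preserves the unit. Applied to short exact sequences, they show that $\Phi$ is exact.

We check the hypotheses of Lemma \ref{unique}. We have $Z\otimes Z\simeq j^*\W^*\simeq\one$. Condition (b) follows from Lemma \ref{tilt} and Proposition \ref{known2}(4).

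The composition factors of $\sP_{p-1}$ are $\sL_{p-1}$, twice, and $\sF_1$. Those of $j^*\Q^{+,1}_{p-1,1}$ are $\X^+_{p-1,1}$ and $Z$, each twice. So $\Phi(\sF_{1,0})$ is an extension of $Z$ by $Z$. It splits, because $\Ext^1_\cD(Z,Z)=\Ext^1_\cD(\one,\one)=0$ \cite[Theorem 4.4.1]{EGNO}. Likewise $\Phi(\sF_{0,1})\simeq2Z$. The Clebsch--Gordan rule now gives (a).

Thus $\cD\simeq\cG$. The remaining assertions follow from Propositions \ref{G} and \ref{quot}.
\end{proof}

\begin{remark}
By Proposition \ref{quot}(1), $M\boxtimes M'\simeq j_!(j^*M\otimes j^*M')$ for every $M'$ whenever $\Hom(M,\cS)=\Ext^1(M,\cS)=0$. So the quantum group computes all of these fusion products in $\cC$ itself. This covers every module $M$ outside the thick blocks.
\end{remark}

\section{The thick blocks}\label{secT}

In $\cD$ the projective objects are injective and form a tensor ideal. We write $\sHom$ for morphisms modulo those that factor through a projective. For $h=h_{r,s}$ we put
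\[
\cD_h=j^*\cC_h,\qquad \sigma h=h_{r^\vee,s},\qquad M_h=j^*\Pi_h,\qquad M'_h=Z\otimes M_{\sigma h}.
\]
Both $M_h$ and $M'_h$ lie in $\cD_h$.

\subsection{The objects $M_h$ and $M'_h$}

\begin{lem}\label{RPi}
Let $R\in\cC$ be rigid. Then $R\boxtimes\Pi_h$ is projective, and it contains the projective cover of a simple module $Y$ with multiplicity $[R^\vee\boxtimes Y:L(h)]$. If $R$ has no minimal quotient, then $R\boxtimes\Pi_h\in\cI$.
\end{lem}

\begin{proof}
The first assertion follows from $\Hom(R\boxtimes\Pi_h,Y)=\Hom(\Pi_h,R^\vee\boxtimes Y)$. The second follows from \eqref{GV}.
\end{proof}

In particular, up to summands in $\cI$, the modules $\K_{r,s}$ act on the $\Pi_h$ by the minimal model fusion rules.

The algebra $\g$ is a direct factor of the tensor product of the restricted quantum groups of $\mathfrak{sl}_2$ at $\zeta_+$ and $\zeta_-$. It is cut out by a central involution \cite[Section 2.1]{FGST2}. Each non-semisimple block of a restricted quantum group is equivalent to the category of $\Z/2$-graded modules over an exterior algebra on two odd generators \cite{Su,FGST3}. (As an algebra, the restricted quantum group at $\zeta_\pm$ is Galois conjugate to the one at $e^{\pi i/p_\pm}$.)

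Theorem \ref{KL} therefore identifies $\cD_h$ with the category of $(\Z/2)^2$-graded modules over the exterior algebra
\[
\Lambda=\Lambda(V),\qquad V=V_1\oplus V_2,\qquad\dim V_i=2,
\]
where $V_1$ has degree $(1,0)$ and $V_2$ has degree $(0,1)$. The simple objects $\X^+_{r,s}$, $\X^-_{r^\vee,s}$, $\X^-_{r,s^\vee}$, $\X^+_{r^\vee,s^\vee}$ lie in degrees $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$. The \emph{parity} of a degree $\gamma$ is the sum $|\gamma|$ of its entries, so the $\X^+$ are even and the $\X^-$ are odd.

The objects $j^*\Q^{\pm,i}$ are outer products of an indecomposable projective and a simple module. Those in $\cD_h$ are thus the degree shifts of $\Lambda/V_2\Lambda$, for $i=1$, and of $\Lambda/V_1\Lambda$, for $i=2$.

Let $U\subset V$ be the graph of an isomorphism $V_2\to V_1$. Let $\bar U$ be the graph of its negative, so that $U\cap\bar U=0$. Define $M(U),M'(U)\in\cD_h$ by
\[
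M(U)_\gamma=(\Lambda/U\Lambda)_{|\gamma|},\qquad M'(U)_\gamma=(\Lambda/U\Lambda)_{|\gamma|+1}.
\]
For $N\in\cD_h$ put
\[
N^U=\{n\in N_{\rm even}\mid Un=0\},\qquad N_U=(N/UN)_{\rm even}.
\]
As a parity-graded $\Lambda(U)$-module, $N$ is the sum of a free module and a module $N_\red$ without free summands.

\begin{lem}\label{MU}
\mbox{}
\begin{enumerate}
\item $\Hom(M(U),N)=N^U$ and $\Hom(N,M(U))=(N_U)^*$. The space $\sHom(M(U),N)$ is the even part of the socle of $N_\red$. The space $\sHom(N,M(U))$ is dual to the even part of the top of $N_\red$.
\item As a parity-graded module, $M(U)=\Lambda/U\Lambda\oplus\Lambda/\bar U\Lambda$. Over $\Lambda(U)$, the first summand is trivial of dimension $(2|2)$ and the second is free of rank one.
\item $M(U)$ is indecomposable. Its top and its socle are each the sum of the two even simple objects. We have $\dim\End M(U)=3$ and $\dim\Hom(M(U),M'(U))=2$.
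\item $\sEnd M(U)=\C\,\id\oplus\C\nu$, where $\nu$ is any non-zero endomorphism with simple image. Let $f:M(U)\to N$ and $f':N\to M(U)$. Up to a fixed non-zero factor, the coefficient of $\nu$ in $f'f$ is the value of the functional $f'$ on the vector $f$.
\end{enumerate}
Statements (1) and (4) also hold for $M'(U)$, with odd parts in place of even parts.
\end{lem}

\begin{proof}
Restriction from $\cD_h$ to parity-graded $\Lambda(U)$-modules has exact left and right adjoints. They are isomorphic, because the Frobenius form of $\Lambda(V/U)$ is even. They send the even trivial module to $M(U)$ and the odd one to $M'(U)$. This gives (1).

Statement (2) is immediate from the definition, and it gives the top, the socle and the dimensions in (3). The space $\End M(U)$ is then spanned by the identity and the two maps from the top to the socle. So it is a local algebra.

Let $u$ be the generator of the first summand in (2). The counit $\tau:M(U)\to\C$ of the right adjunction is the coefficient of $\Lambda^2(V/U)\,u$. A homogeneous socle vector has non-zero components in both summands. Hence $\tau(\nu u)\neq0$, whereas $\tau(u)=0$. Finally, $\tau(f'f(u))$ is the value of $f'$ on $f$. This gives (4).
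\end{proof}

\begin{prop}\label{Mh}
There is a subspace $U=U_h$ with $M_h\simeq M(U)$ and $M'_h\simeq M'(U)$.
\end{prop}

\begin{proof}
For rigid $R$, Proposition \ref{quot}(3) gives $\dim\Hom(M_h,j^*R)=[R:L(h)]$. Taking for $R$ the four non-minimal indecomposable projectives shows that $\dim M_h=8$. Taking $R=\Q^{\pm,i}$ shows that $M_h/V_2M_h$ and $M_h/V_1M_h$ have dimension one in each even degree and vanish in odd degrees. It follows that $V_1M_h=V_2M_h$. It also follows that $M_h$ is free over $\Lambda(V_1)$ and over $\Lambda(V_2)$, on two vectors $a,b$ of degrees $(0,0)$ and $(1,1)$.

Thus there are isomorphisms $\varphi,\psi:V_2\to V_1$ with $wb=\varphi(w)a$ and $wa=\psi(w)b$. The relation $w^2a=0$ gives $\psi(w)\wedge\varphi(w)=0$ for all $w$. So $\psi$ is a multiple of $\varphi$, and after rescaling $b$ we have $\psi=\varphi$. Then $a+b$ is killed by $U=\{w-\varphi(w)\}$. This vector defines a surjection $M(U)\to M_h$, which is an isomorphism by dimension.

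The functor $Z\otimes-$ reverses the signs of the modules $\PP^\pm$ and $\Q^{\pm,i}$. So the same argument gives $M'_h\simeq M'(U')$ for some $U'$. It remains to show that $U'\in\{U,\bar U\}$.

The object $Q=j^*\Q^{+,1}_{1,1}$ has layers $\one$, $2\X^-_{p-1,1}$, $\one$. By Lemma \ref{RPi}, $Q\otimes M_h$ is projective, and $\X^-_{p-1,1}\otimes M_h$ is the sum of $M'_h$ and a projective. Let $\Omega M_h$ be the kernel of the projective cover of $M_h$; it has dimension $24$. Up to projective summands, $\rad Q\otimes M_h$ is isomorphic to $\Omega M_h$. Up to projective summands, it is also an extension of $2M'_h$ by $M_h$. This extension has dimension $24$, so it is isomorphic to $\Omega M_h$ by Krull--Schmidt. Hence there is a surjection $\Omega M_h\to M'(U')$.

The object $\Omega M_h$ is induced from $\rad\Lambda(U)$. So the surjection corresponds to a $\Lambda(U)$-map
\[
g:\rad\Lambda(U)\to\Lambda/U'\Lambda\oplus\Lambda/\bar U'\Lambda
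\]
whose image is not contained in the radical. After exchanging $U'$ and $\bar U'$ if necessary, the constant term of the first component of $g(v)$ is a non-zero linear form $\ell(v)$ on $U$. From $vg(v)=g(v^2)=0$ we get $\ell(v)v\in U'$ for all $v\in U$. Hence $U=U'$.
\end{proof}

\subsection{The abelian category $\cC_h$}

Fix a basis $u_1,u_2$ of $U=U_h$. For $N\in\cD_h$ we have the multiplication map $u_1u_2:N_U\to N^U$ and the canonical map ${\rm can}:N^U\to N_U$. Every block of $\cC$ that is not thick is equivalent under $j^*$ to a block of $\g$-mod. So the next theorem completes the description of the abelian category $\cC$.

\begin{thm}\label{abelian}
The block $\cC_h$ is equivalent to the category of quadruples $(N,H,t,\rho)$, where $N$ is a finite-dimensional $(\Z/2)^2$-graded $\Lambda$-module, $H$ is a finite-dimensional vector space, and
\[
N_U\xrightarrow{\ t\ }H\xrightarrow{\ \rho\ }N^U,\qquad
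\rho\circ t=u_1u_2,\qquad t\circ{\rm can}\circ\rho=0.
\]
Moreover $\Pi_h^*\simeq\Pi_h$, so $M_h$ is self-dual.
\end{thm}

\begin{proof}
We have $\Hom(\Pi_h,j_*N)=N^U$. The functors $\Hom(\Pi_h,j_!N)$ and $N_U$ are both right exact in $N$. For projective $N$ both map isomorphically to $N^U$: the first by Proposition \ref{quot}(3), the second by $u_1u_2$. Hence
\begin{equation}\label{jmult}
\Hom(\Pi_h,j_!N)=N_U,\qquad\Hom(\Pi_h,j_*N)=N^U,
\end{equation}
and the natural map between these spaces is $u_1u_2$.

Let $\widetilde\cM$ be the category of quadruples that satisfy only the first relation. The maps $j_!j^*M\to M\to j_*j^*M$ define an exact functor
\[
\Theta:\cC_h\to\widetilde\cM,\qquad M\mapsto\bigl(j^*M,\Hom(\Pi_h,M),t,\rho\bigr).
\]
For $P\in\cI$ the map $t$ of $\Theta P$ is invertible, so $\Theta P$ represents the functor $(N,H,t,\rho)\mapsto\Hom(j^*P,N)$. The functor $(N,H,t,\rho)\mapsto H$ is represented by
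\[
\widetilde\Pi=\bigl(M_h,\ \C\oplus(M_h)_U\bigr).
\]
Here $t$ is the inclusion and $\rho(1)$ is the generator $u$ of $M_h$.

The element $\id\in\End\Pi_h$ gives a map $\widetilde\Pi\to\Theta\Pi_h$. It is surjective, because the largest quotient of $\Pi_h$ in $\cS$ is $L(h)$. We have $\dim(M_h)_U=3=[\Pi_h:L(h)]$. So its kernel is $(0,H_0)$ for a line $H_0\subset\ker\rho$.

Let $\cM\subset\widetilde\cM$ consist of the objects $Y$ such that every map $\widetilde\Pi\to Y$ kills $H_0$. Then $\Theta$ takes values in $\cM$ and sends the projectives of $\cC_h$ to projective generators of $\cM$. It preserves $\Hom$ from projectives. Hence $\Theta:\cC_h\to\cM$ is an equivalence.

Choose $0\neq\kappa\in\Lambda^2V_1$. It is central of degree $(0,0)$, and it does not lie in $U\Lambda$. By Lemma \ref{MU}(2), the kernel of $\rho$ on $\widetilde\Pi$ is spanned by the classes of $u$ and $\kappa u$. These elements impose the relations $t\circ{\rm can}\circ\rho=0$ and $t\circ{\rm can}\circ\kappa\circ\rho=0$, respectively.

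Suppose that $H_0=\C\kappa u$. Then $\cM$ contains the object with $N=\X^+_{r,s}$, $H=\C^2$, $t$ injective, $\rho$ surjective and $\rho t=0$. This is a non-split extension of $\K_{r,s}$ by $L(h)$, which contradicts Proposition \ref{known1}(3). So $H_0=\C(u+\mu\kappa u)$ for some $\mu\in\C$.

The assignment $v\mapsto v(1+\mu\kappa/2)$, for $v\in V$, is a graded automorphism of $\Lambda$. It preserves the ideal $U\Lambda$ and multiplies $u_1u_2$ by $1+\mu\kappa$. Twist $N$ by this automorphism and replace $\rho$ by $(1+\mu\kappa)\rho$. This carries $\cM$ to the category in the statement.

Each homogeneous socle vector of $M_h$ maps to a non-zero multiple of $\kappa u$ in $(M_h)_U$, and $\kappa u\notin H_0$. So $\Pi_h$ has no non-minimal simple submodule. The kernel of $\rho$ on $\Theta\Pi_h$ is one-dimensional, so the socle of $\Pi_h$ is $L(h)$. Thus $\Pi_h$ embeds in the injective hull $\Pi_h^*$ of $L(h)$, which has the same length. The last assertion now follows from Proposition \ref{quot}(2).
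\end{proof}

\section{Fusion rules for $\Pi_h$ and rigid modules}\label{secF}

In this section $M=M_{h_{1,1}}$ and $M'=M'_{h_{1,1}}$. We fix a surjection $\varepsilon:\Pi\to\W$. We also write $\varepsilon:M\to\one$ for its image in $\cD$, and we let $M^\circ\subset M$ be the kernel of the latter.

\subsection{An exactness property of $\boxtimes$}

The module $\Pi$ is not a quotient of a rigid module, so the usual flat resolutions are not available. We prove the exactness that we need directly.

\begin{lem}\label{flat}
Let $0\to Y\to E\to\W\to0$ be exact in $\cC$. Then $Y\boxtimes N\to E\boxtimes N$ is injective for every $N\in\cC$.
\end{lem}

\begin{proof}
Put $X=Y\boxtimes N$, and let $\Y$ be its universal intertwining operator. We construct a module $\widetilde X\supset X$ and extend $\Y$ to an intertwining operator of type $\binom{\widetilde X}{E\;N}$. Then the inclusion $X\to\widetilde X$ factors through $E\boxtimes N$, which proves the lemma.

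\emph{Step 1: the operators.} Let $v\in E$ lift the vacuum. Then $a_{(j)}v\in Y$ for all $a\in\W$ and $j\geq0$. Put
\[
B_n(a,z)=\sum_{j\geq0}\binom njz^{n-j}\,\Y(a_{(j)}v,z).
\]
The commutator formula and the identity $a_{(j)}L_{-1}=L_{-1}a_{(j)}+ja_{(j-1)}$ give
\[
[a_{(n)},\Y(L_{-1}v,z)]=\partial_zB_n(a,z).
\]
Let ${\rm CT}$ denote the coefficient of $z^0(\log z)^0$. Let $\int$ denote the formal antiderivative whose ${\rm CT}$ is zero. On $\widetilde X=X\oplus N$ define $\tilde a_{(n)}$ to be $a_{(n)}$ on $X$. For $m\in N$ put
\[
\tilde a_{(n)}m=a_{(n)}m+{\rm CT}\,B_n(a,z)m,\qquad
\phi(z)m=m+\int\Y(L_{-1}v,z)m\,dz.
\]
The series $\widetilde Y(a,x)=\sum_n\tilde a_{(n)}x^{-n-1}$ is truncated below on each vector, and the vacuum acts as the identity. By construction,
\begin{equation}\label{comm}
\tilde a_{(n)}\phi(z)-\phi(z)a_{(n)}=B_n(a,z).
\end{equation}
Hence $\phi$ is \emph{local}: for large $k$,
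\[
(x-z)^k\bigl(\widetilde Y(a,x)\phi(z)-\phi(z)Y_N(a,x)\bigr)=0.
\]

\emph{Step 2: $\widetilde X$ is a module.} For $a,b\in\W$ and $n\in\Z$, consider the defect in the Borcherds identity,
\begin{align*}
D={}&(x_1-x_2)^n\widetilde Y(a,x_1)\widetilde Y(b,x_2)-(-x_2+x_1)^n\widetilde Y(b,x_2)\widetilde Y(a,x_1)\\
&-\sum_{j\geq0}\widetilde Y(a_{(n+j)}b,x_2)\,\frac{\partial_{x_2}^j}{j!}\,x_1^{-1}\delta(x_2/x_1).
\end{align*}
Only finitely many elements of $\W$ occur in $D$. So after multiplying by $(x_1-z)^k(x_2-z)^k$ with $k$ large, we may move $\phi(z)$ to the left through $D$. The Borcherds identity on $N$ then gives
\[
(x_1-z)^k(x_2-z)^kD\phi(z)m=0.
\]
But $D$ vanishes on $X$, so $D\phi(z)m=Dm$ is independent of $z$. The coefficient of $z^{2k}$ gives $Dm=0$. Thus $\widetilde X$ is a module. It is an extension of $N$ by $X$, so it lies in $\cC$.

\emph{Step 3: the intertwining operator.} Let $\mathcal F$ be the space of local fields $\psi(z)$ from $N$ to $\widetilde X$ that satisfy $[L_{-1},\psi(z)]=\partial_z\psi(z)$. Here a field is a finite sum of terms $z^\alpha(\log z)^k\psi_{\alpha,k}(z)$ with $\psi_{\alpha,k}(z)\in\Hom(N,\widetilde X((z)))$. Under the $n$-th products, $\mathcal F$ is a weak $\W$-module, and module maps $E\to\mathcal F$ are intertwining operators. This is Li's theorem \cite{Li2}. Logarithms cause no change, since locality and the $n$-th products treat each $\psi_{\alpha,k}$ separately.

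The operator $\Y$ is a module map $Y\to\mathcal F$. Let $\Gamma\subset E\oplus\mathcal F$ be its graph. By \eqref{comm}, $\phi\in\mathcal F$ and $L_{-1}\phi=\Y(L_{-1}v,\cdot)$. So $L_{-1}$ kills the class of $(v,\phi)$ in $(E\oplus\mathcal F)/\Gamma$. This class is therefore the image of the vacuum under a module map from $\W$ \cite{Li1}.

Let $E'\subset E\oplus\mathcal F$ be the preimage of the image of this map. The projection $E'\to E$ induces isomorphisms $\Gamma\to Y$ and $E'/\Gamma\to\W$. So $E'$ is the graph of a module map $E\to\mathcal F$ that extends $\Y$.
\end{proof}

\begin{prop}\label{seq}
For every $R\in\cC$ there is an exact sequence
\[
0\to j_!(M^\circ\otimes j^*R)\to\Pi\boxtimes R\xrightarrow{\ \varepsilon\boxtimes1\ }R\to0.
\]
\end{prop}

\begin{proof}
Let $\Omega$ be the kernel of $\varepsilon:\Pi\to\W$. We have $\Hom(\Omega,L)\simeq\Ext^1(\W,L)=0$, so $j_!M^\circ\to\Omega$ is surjective. In the notation of the proof of Proposition \ref{Mh}, $M^\circ=\Lambda b$. Hence $j_!M^\circ$ is a quotient of $\PP^+_{p-1,q-1}$, and $[j_!M^\circ:L]\leq2=[\Omega:L]$. Thus $\Omega\simeq j_!M^\circ$. Now apply Lemma \ref{flat} and Proposition \ref{quot}(1).
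\end{proof}

\subsection{Tensor products $\Pi_h\boxtimes\bullet$}

For interior $(r,s)$ define
\[
\mathcal B_{r,s}=\bigoplus_{i,j\geq0}(\delta_{i>0}+\delta_{j>0})\,\PP^+_{r^\vee+2i,\,s^\vee+2j},
\]
where the sum is over $r^\vee+2i\leq p$ and $s^\vee+2j\leq q$.

\begin{prop}\label{KPi}
Let $(r,s)$ be interior and $h=h_{r,s}$. Then
\[
\K_{r,s}\boxtimes\Pi=\Pi_h\oplus\mathcal B_{r,s},\qquad
\X^+_{r,s}\boxtimes\Pi=\rad\Pi_h\oplus\mathcal B_{r,s},\qquad
L(h)\boxtimes\Pi=L(h),
\]
and $\X^-_{r,s}\boxtimes\Pi=Z\boxtimes(\Pi_h\oplus\mathcal B_{r,s})$.
\end{prop}

\begin{proof}
By Lemma \ref{RPi}, the first formula amounts to computing the numbers $[\K_{r,s}\boxtimes Y:L]$ for simple $Y$. Minimal $Y$ contribute one copy of $\Pi_h$. For the other $Y$ we use
\[
\K_{r,s}\boxtimes\X^\pm_{r',s'}=\X^\pm_{1,1}\boxtimes\Phi_0(\sL_{r,s}\otimes\sL_{r',s'})
\]
and the Clebsch--Gordan rule for tilting modules,
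\[
\sL_r\otimes\sL_{r'}=\bigoplus_{k=|r-r'|+1}^{\min(r+r'-1,\,2p-r-r'-1)}\sL_k\ \oplus\bigoplus_{2p-r-r'<k\leq p}\sP_k,
\]
where $k+r+r'$ is odd. Since $r<p$, the module $\sP_1$ does not occur. The module $\sL_{p-1}$ occurs if and only if $r'=r^\vee$. The module $\sP_{p-1}$ occurs if and only if $r'=r^\vee+2i$ with $i>0$. The same holds in the second variable.

By Proposition \ref{known1}, the only summands that can contain $L$ are therefore $\Q^{+,1}_{p-1,q-1}$, $\Q^{+,2}_{p-1,q-1}$ and $\PP^+_{p-1,q-1}$. They contain it once, once and twice. This gives $\mathcal B_{r,s}$.

The third formula follows from $L\boxtimes\Pi=L$, and the last from $\X^-_{r,s}=Z\boxtimes\K_{r,s}$. The image of $\X^+_{1,1}\boxtimes\Pi\to\Pi$ is $\rad\Pi$. By Proposition \ref{seq} these two modules have the same length, so they are isomorphic. Tensoring $0\to\rad\Pi\to\Pi\to L\to0$ with $\K_{r,s}$ gives the second formula.
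\end{proof}

For a simple object $X\in\cD$ we thus have
\[
M\otimes X\simeq M_X\oplus B_X
\]
with $B_X$ projective. Here $M_X=M_h$ if $X\in\cD_h$ is even, and $M_X=M'_h$ if $X\in\cD_h$ is odd. If $X$ is not in a thick block, then $M_X=0$ by Lemma \ref{RPi}.

Since $\Pi$ is projective, we can choose $\Delta:\Pi\to\Pi\boxtimes\Pi$ with $(1\boxtimes\varepsilon)\Delta=\id$. We use the same letter for its image in $\cD$.

\begin{lem}\label{summand}
Let $N\in\cD_h$, and suppose that $N_\red$ is a trivial $\Lambda(U_h)$-module of dimension $(n|n')$. Then
\[
M\otimes N\simeq nM_h\oplus n'M'_h\oplus(\text{\rm projective}).
\]
More precisely, let $X\in\cD_h$ be simple, and let $f_l:M\otimes X\to N$ represent a basis of $\sHom(M\otimes X,N)$. Then the maps $(1\otimes f_l)(\Delta\otimes1)$, restricted to $M_X$, define a split injection $\bigoplus_lM_X\to M\otimes N$.
\end{lem}

\begin{proof}
The object $M$ is self-dual. Dualizing $\varepsilon$ and $\Delta$ gives a non-zero $\eta:\one\to M$ and a morphism $m:M\otimes M\to M$ with $m(1\otimes\eta)=\id$. We have $\varepsilon\eta=0$, and $\sEnd M=\C\,\id\oplus\C\eta\varepsilon$ by Lemma \ref{MU}(4).

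For $g\in\End M$, let $\chi(g)\in\C$ be the class of $m(1\otimes g)\Delta$ modulo the radical of $\End M$. Then $\chi$ factors through $\sEnd M$, and $\chi(\eta\varepsilon)=1$. Replacing $m$ by $m\bigl(1\otimes(\id-\chi(\id)\eta\varepsilon)\bigr)$, we may assume that $\chi(\id)=0$.

The unit is a summand of $X\otimes X$, by the Clebsch--Gordan rule above. So $g\mapsto g\otimes1$ is an injective algebra map $\sEnd M\to\sEnd(M\otimes X)=\sEnd M_X$. Both algebras are two-dimensional, so it is an isomorphism, and $\eta\varepsilon\otimes1$ spans the radical.

Since $N_\red$ is trivial, the pairing in Lemma \ref{MU}(4) is perfect. So there are $f'_k:N\to M\otimes X$ such that, stably, $f'_kf_l=g_{kl}\otimes1$ with $\chi(g_{kl})=\delta_{kl}$. Then, stably,
\[
(m\otimes1)(1\otimes f'_k)\circ(1\otimes f_l)(\Delta\otimes1)=\bigl(m(1\otimes g_{kl})\Delta\bigr)\otimes1.
\]
This matrix is the identity modulo the radical of $\End M_X$. This proves the second assertion.

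The objects $M_h$ and $M'_h$ are indecomposable and not isomorphic. So $M\otimes N\simeq nM_h\oplus n'M'_h\oplus Y$ for some $Y$. For every simple $X$ we have $\sHom(X,M\otimes N)=\sHom(M_X,N)$. This has dimension $n$ for even $X\in\cD_h$, dimension $n'$ for odd $X\in\cD_h$, and it vanishes otherwise. The socles of the summands $nM_h$ and $n'M'_h$ already account for these dimensions. Hence $\sHom(X,Y)=0$ for all simple $X$, and $Y$ is projective.
\end{proof}

\begin{thm}\label{PiPi}
We have
\begin{align*}
\Pi\boxtimes\Pi\simeq{}&\Pi\oplus(\W^*\boxtimes\Pi)\oplus2(Z\boxtimes\Pi_{h_{p-1,1}})\oplus\PP^+_{1,1}\oplus\PP^+_{p-1,q-1}\\
&\oplus2\mathcal B_{p-1,q-1}\oplus2\,Z\boxtimes(\mathcal B_{p-1,1}\oplus\mathcal B_{1,q-1}).
\end{align*}
Here $\W^*\boxtimes\Pi=j_!M$ and $Z\boxtimes\Pi_{h_{p-1,1}}=j_!M'$ are indecomposable and not projective. In general,
\[
\Pi_h\boxtimes\Pi_{h'}\simeq\bigoplus_{h''}N_{hh'}^{h''}\bigl(\Pi_{h''}\oplus j_!M_{h''}\oplus2j_!M'_{h''}\bigr)\oplus P,
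\]
where $N_{hh'}^{h''}$ are the fusion coefficients of the minimal model and $P\in\cI$. The module $P$ is determined by the first formula, Lemma \ref{RPi} and the identity $[\Pi_{h_{r,s}}]=[\K_{r,s}][\Pi]-[\mathcal B_{r,s}]$ in the split Grothendieck ring.
\end{thm}

\begin{proof}
By Lemmas \ref{MU}(2) and \ref{summand}, $M\otimes M\simeq2M\oplus2M'\oplus P_0$ with $P_0$ projective. Let $\Sigma$ be the set of the four simple objects in the block of $M$. Let $P_X$ denote the projective cover of a simple object $X$.

We have $\Hom(M\otimes M,X)=\Hom(M,M_X\oplus B_X)$. So the multiplicity of $P_X$ in $P_0$ is
\[
\dim\Hom(M,M_X)-2\delta_{X\in\Sigma}+\dim\Hom(M,B_X).
\]
By Lemma \ref{MU}(3), the first two terms add up to $1$ for the two even $X\in\Sigma$, and to $0$ for every other $X$.

Let $b(X,X')$ be the multiplicity of $P_{X'}$ in $B_X$. Each object of $\Sigma$ occurs twice in $M$, so the last term equals $2\sum_{X'\in\Sigma}b(X,X')$. Now
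\[
b(X,X')=\dim\Hom(M\otimes X,X')-\dim\Hom(M_X,X').
\]
The first term is symmetric in $X$ and $X'$, because simple objects are self-dual. The second is symmetric by Lemma \ref{MU}(3). Therefore
\[
P_0\simeq\PP^+_{1,1}\oplus\PP^+_{p-1,q-1}\oplus2\bigoplus_{X'\in\Sigma}B_{X'}.
\]
By Proposition \ref{KPi}, the four objects $B_{X'}$ are $0$, $\mathcal B_{p-1,q-1}$, $Z\otimes\mathcal B_{p-1,1}$ and $Z\otimes\mathcal B_{1,q-1}$.

The sequence of Proposition \ref{seq} splits for $R=\Pi$. Hence $\Pi\boxtimes\Pi\simeq\Pi\oplus j_!(M^\circ\otimes M)$. Applying $j^*$ and cancelling $M$ gives $M^\circ\otimes M\simeq M\oplus2M'\oplus P_0$. This is the first formula. The modules $\W^*$ and $Z$ lie in the image of $j_!$, so Proposition \ref{quot}(1) identifies the second and third summands.

The general formula follows by tensoring with $\K_{r,s}\boxtimes\K_{r',s'}$ and using Proposition \ref{KPi} together with Lemmas \ref{ideal} and \ref{RPi}.
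\end{proof}

\begin{remark}
For $(p,q)=(2,3)$, in the notation of \cite{GRW}, the theorem reads
\begin{align*}
\PP(0)\boxtimes\PP(0)={}&\PP(0)\oplus\bigl(\W^*\boxtimes\PP(0)\bigr)\oplus2\bigl(\W(7)\boxtimes\PP(0)\bigr)\\
&\oplus\PP(1)\oplus\PP(2)\oplus2\PP(\tfrac13)\oplus2\PP(\tfrac{10}3).
\end{align*}
The corresponding $\g$-modules have dimensions $12^2$ on the left and $12+12+24+24+24+24+24$ on the right.
\end{remark}

\subsection{The classification of rigid modules}

\begin{thm}\label{rigid}
For $R\in\cC$ the following conditions are equivalent.
\begin{enumerate}
\item $R$ is rigid.
\item The functor $R\boxtimes-$ is exact.
\item $R\boxtimes\Pi$ is projective.
\item $R\simeq j_*N$ for some $N\in\cD$ with the following property. For each $h$, the component of $N$ in $\cD_h$ restricts to $\Lambda(U_h)$ as the sum of a free module and an even trivial module.
\end{enumerate}
Thus $j^*$ is a braided monoidal equivalence from the category of rigid $\W$-modules to the full subcategory of $\cG$ defined by the property in (4).
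\end{thm}

\begin{proof}
The implication (1)$\Rightarrow$(2) is standard, and (2)$\Rightarrow$(3) follows from \eqref{GV}.

(3)$\Rightarrow$(1). By Lemma \ref{ideal} and Proposition \ref{KPi}, $P\boxtimes R$ is projective for every projective $P$. So $[R,-]$ is exact. Consider the canonical map
\[
\gamma_Y:[R,\W]\boxtimes Y\to[R,Y].
\]
Its source is right exact in $Y$, and it is an isomorphism for rigid $Y$.

Every simple module is a quotient of a rigid one, namely of some $\PP^\pm_{r,s}$ or $\K_{r,s}$. So $\gamma_Y$ is surjective for simple $Y$, and then for all $Y$ by induction on length. Next write a simple $Y$ as $R_0/Y'$ with $R_0$ rigid. Since $\gamma_{Y'}$ is surjective and $\gamma_{R_0}$ is bijective, $\gamma_Y$ is injective. A second induction on length shows that every $\gamma_Y$ is an isomorphism. The case $Y=R$ says that $R$ is rigid.

(1)$\Rightarrow$(4). By Proposition \ref{quot}(3), $R=j_*N$ with $N=j^*R$. By (3), $M\otimes N$ is a sum of projectives and objects $M_{h'}$, whose tops and socles are even. So for an odd simple $X\in\cD_h$,
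\[
\sHom(M'_h,N)=\sHom(X,M\otimes N)=0,\qquad
\sHom(N,M'_h)=\sHom(M\otimes N,X)=0.
\]
By Lemma \ref{MU}(1), the top and the socle of $N_\red$ are even. As $N_\red$ has no free summand, $u_1u_2$ kills it. So $UN_\red$ is odd and lies in the socle. Hence $UN_\red=0$, and $N_\red$ is trivial and even.

(4)$\Rightarrow$(3). Let $n_h$ be the dimension of the trivial summand for the block $\cD_h$. Components of $N$ outside the thick blocks become projective after tensoring with $M$. So Lemma \ref{summand} gives
\[
M\otimes N\simeq\bigoplus_hn_hM_h\oplus j^*P,\qquad P\in\cI.
\]
For each $h$, choose $(r,s)$ with $h=h_{r,s}$, and choose maps $f_l$ as in that lemma for $X=\X^+_{r,s}$. By adjunction they lift to maps $f_l:\Pi\boxtimes\K_{r,s}\to j_*N=R$. Restrict $(1\boxtimes f_l)(\Delta\boxtimes1)$ to the summand $\Pi_h$, and lift the inclusion of a projective complement. We obtain a morphism
\[
\varphi:P':=\bigoplus_hn_h\Pi_h\oplus P\longrightarrow\Pi\boxtimes R
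\]
such that $j^*\varphi$ is an isomorphism. We show that $\varphi$ is itself an isomorphism.

The cokernel of $\varphi$ lies in $\cS$, so for surjectivity it suffices to apply $L\boxtimes-$. This functor inverts $\varepsilon$, hence also $\Delta$. We have
\[
(\varepsilon\boxtimes1)(1\boxtimes f_l)(\Delta\boxtimes1)=f_l\circ\bigl((\varepsilon\boxtimes1)\Delta\boxtimes1\bigr).
\]
So it suffices to show that the $f_l$ jointly surject onto $L\boxtimes R$. This module is the cokernel of $j_!N\to j_*N$. By \eqref{jmult},
\[
\Hom(\Pi_h,L\boxtimes R)=N^U/u_1u_2N_U=\sHom(M_h,N),
\]
and the $f_l$ form a basis of this space. Thus $\varphi$ is surjective.

The kernel of $\varphi$ also lies in $\cS$, so it remains to compare the multiplicities of $L(h)$. We apply $(-)_U$ and $(-)^U$ to components in $\cD_h$. Condition (4) gives $\dim N^U=\dim N_U$. Proposition \ref{seq}, formula \eqref{jmult} and the right exactness of $(-)_U$ then give
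\[
[\Pi\boxtimes R:L(h)]=\dim(M^\circ\otimes N)_U+\dim N^U\geq\dim(M\otimes N)_U.
\]
The right-hand side equals $3n_h+[P:L(h)]=[P':L(h)]$. Hence $\varphi$ is injective, and $\Pi\boxtimes R$ is projective.

The last assertion follows from Proposition \ref{quot}(3) and Theorem \ref{KL}.
\end{proof}

\begin{remark}
Every module outside the thick blocks is rigid, since the property in (4) is then vacuous. In a thick block, let $U'$ be any graph with $U'\cap U_h=U'\cap\bar U_h=0$. Then $M(U')$ is free over $\Lambda(U_h)$, so $j_*M(U')$ is rigid. This gives a continuous family of indecomposable rigid modules. On the other hand, the modules $\X^\pm_{r,s}$ with $(r,s)$ interior, $L(h)$ and $\Pi_h$ all fail condition (4).
\end{remark}

\end{document}
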